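\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\def\mcb{{\mathcal B}} \def\mcc{{\mathcal C}} \def\mcd{{\mathcal D}}
\def\mce{{\mathcal E}} \def\mck{{\mathcal K}} \def\mco{{\mathcal O}}
\def\mcp{{\mathcal P}} \def\mcr{{\mathcal R}} \def\mcu{{\mathcal U}}
\def\mcv{{\mathcal V}} \def\mcy{{\mathcal Y}}
\def\bn{{\mathbf n}} \def\sA{{\mathsf A}}
\def\p{\partial} \def\la{\lambda} \def\eps{\epsilon} \def\ls{\lesssim}
\def\supp{\operatorname{supp}} \def\Ric{\operatorname{Ric}}
\def\dv{\operatorname{div}} \def\tr{\operatorname{tr}}

\begin{document}
\title[Light ray tomography for the Einstein equations]{Light ray tomography for the Einstein equations on globally hyperbolic Lorentzian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

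\begin{abstract}
For smooth globally hyperbolic solutions of the Einstein--Euler equations, we show that the temperature of the cosmic microwave background, measured together with the metric near one world line issuing from the surface of last scattering, determines the past of the observer back to that surface, up to local isometry. We also prove that solutions of wave equations on any globally hyperbolic manifold of dimension $n+1\geq3$ are determined in the past of an observer by their light ray transform. No smallness, symmetry, analyticity or convexity is assumed, and conjugate points are allowed.
\end{abstract}
\maketitle

\section{Introduction}
Let $(M,g)$ be a smooth connected globally hyperbolic manifold of dimension $n+1$, $n\geq2$, and signature $(-,+,\dots,+)$. Let $\Sigma$ be a smooth space-like Cauchy hypersurface and $M^+=J^+(\Sigma)$. For a future pointing light-like vector $v$, the geodesic $\gamma_v$ with $\dot\gamma_v(0)=v$ meets $\Sigma$ at one parameter value $s(v)$, which depends smoothly on $v$. We study the light ray transform
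\[
Lf(v)=\int_{s(v)}^0f(\gamma_v(s))\,ds
\]
and the nonlinear problem from which it arises. Sachs and Wolfe \cite{SaWo} found that the anisotropy of the cosmic microwave background (CMB) is expressed, to first order, through a light ray transform of the metric perturbation. The transform loses time-like singularities \cite{LOSU2}, can lose light-like ones \cite{Wa1}, and is unstable \cite{BMO}. In cosmology, however, the unknown satisfies field equations. We show that this gives uniqueness, without linearizing.

To state the main result, we fix constants $\Lambda,\rho_*$ and $T_*>0$, and a smooth equation of state $p=p(\rho)$ with $\rho+p>0$. We assume that either $0<p'<1$ or $p\equiv0$ (dust). A \emph{cosmological model} consists of $(M,g,\Sigma)$ as above with $n=3$, a smooth density $\rho$ and a smooth future pointing unit time-like vector field $u$, such that
\begin{equation}\label{eq-ein}
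\begin{gathered}
\Ric-\tfrac12(\tr\Ric)g+\Lambda g=(\rho+p)u\otimes u+pg,\\
\rho=\rho_*\ \text{ and }\ d\rho\neq0\ \text{ on }\Sigma.
\end{gathered}
\end{equation}
Here $\Sigma$ is the surface of last scattering, and $d\rho\neq0$ holds if the fluid is expanding there. Photons are released on $\Sigma$ with temperature $T_*$ in the rest frame of the fluid, and then move as test particles. The energy at emission and the observed temperature are
\[
\mce(v)=-g(u,\dot\gamma_v)\big|_{s=s(v)},\qquad T(v)=T_*\frac{-g(u,v)}{\mce(v)}.
\]
An \emph{observer} is a smooth future pointing time-like curve $\mu:[0,1]\to M^+$ with $\mu(0)\in\Sigma$. Its \emph{observable region} is $I^-(\mu(1))\cap M^+$.

\begin{theorem}\label{thm-main}
Let $(M_j,g_j,\Sigma_j,\rho_j,u_j)$, $j=1,2$, be cosmological models with observers $\mu_j$ and observable regions $\mcp_j$. Let $\iota:\mcu_1\to\mcu_2$ be an isometry between connected open neighborhoods of $\mu_1,\mu_2$ in $M_1^+,M_2^+$, with $\iota\circ\mu_1=\mu_2$. Suppose that
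\[
T_2(d\iota\,v)=T_1(v)
\]
for all future pointing light-like $v$ based in $\mcu_1$. Then there are a connected Lorentzian manifold with boundary $\mcp$ and surjective local isometries $\pi_j:\mcp\to\mcp_j$ such that $\pi_1^*(\rho_1,u_1)=\pi_2^*(\rho_2,u_2)$, and $\iota$ is a branch of $\pi_2\circ\pi_1^{-1}$ along $\mu_1([0,1))$.

Suppose in addition that, in each model, any two time-like curves from the same point of $\mcp_j$ to $\mu_j(1)$ are homotopic through such curves. Then $\pi_2\circ\pi_1^{-1}:\mcp_1\to\mcp_2$ is an isometry.
\end{theorem}

The region is optimal, because the data depend only on the causal past of $\mcu_j$, and $\mcu_j$ can be arbitrarily thin. One cannot expect a global isometry in general, because a flat Friedmann model and its quotient by a lattice give the same data. The temperature is needed: a spherically symmetric dust solution can be Friedmann near its center and inhomogeneous farther out. As a special case, if the data near one world line are those of a Friedmann model, then the whole observable region is locally Friedmann. The theorem of Ehlers, Geren and Sachs \cite{EGS} draws such a conclusion from the isotropy of the radiation at every point of the region.

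Next, we consider the linear problem in any dimension $n\geq2$. Let $P$ be the sum of $\Box=\nabla^a\nabla_a$ and a first order operator with smooth coefficients.

\begin{theorem}\label{thm-obs}
Let $\mu$ be an observer, and let $f\in C^\infty(M^+)$ satisfy $Pf=0$. If $Lf(v)=0$ for all $v$ based in a neighborhood of $\mu$ in $M^+$, then $f=0$ on $J^-(\mu(1))\cap M^+$.
\end{theorem}

\begin{theorem}\label{thm-slab}
Suppose $\Sigma$ is not compact, and let $\Sigma'\subset I^+(\Sigma)$ be another smooth space-like Cauchy hypersurface. Let $f\in C^\infty(M)$ satisfy $Pf=0$ and have compactly supported Cauchy data. If $Lf(v)=0$ for all $v$ based on $\Sigma'$, then $f=0$.
\end{theorem}

The function $t-\frac12$ on $[0,1]\times\mathbb T^n$ shows that non-compactness is needed here. Vasy and Wang \cite{VaWa} proved the conclusion of Theorem \ref{thm-slab}, with a stability estimate, for the Minkowski metric and its small perturbations. Chung and Wang \cite{ChWa} treated partial data in the flat case; see also \cite{Wa2,Wa3}. Lassas, Oksanen, Stefanov and Uhlmann \cite{LOSU1} recovered space-like singularities in the linearized CMB problem. For functions that satisfy no equation, injectivity of the transform is known, under further geometric assumptions, for analytic metrics \cite{Ste} and stationary metrics \cite{FIO}. We do not know of an earlier uniqueness theorem for the nonlinear CMB problem without symmetry. Other determinations of a spacetime near an observer use different data: galaxy observations on a light cone \cite{ENMSW}, light sources filling an open set \cite{KLU}, or active measurements \cite{KLOU}. We remark that our theorems concern smooth solutions and give no stability estimate, and that the observer has to start on $\Sigma$.

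We prove the theorems by sweeping the past of the observer with light cones. A Carleman estimate shows that the difference of two solutions can first touch a cone only on $\Sigma$. There the estimate leaves the Cauchy data as an error term. The main point is that the measurements control this term. In the weighted norms, the integral of a wave along a beam of light rays is again nearly a wave (Lemma \ref{lm-ray}), and this converts the integral data into differential equations on $\Sigma$.

Several tools come from earlier work. The Carleman estimates are classical, see \cite[Chapter 28]{Ho4}. Coupling a wave equation for the curvature to transport equations is the method of Alexakis \cite{Al} and Ionescu and Klainerman \cite{IoKl}; see also \cite{WoYu}. Unique continuation outside a light cone was used for an inverse problem in \cite{AFO}. Regaining a derivative by elliptic estimates on sections of null hypersurfaces is familiar from \cite{ChKl}.

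The plan of the paper is the following. Section \ref{sec-pre} contains the geometric construction and the weighted estimates. In Section \ref{sec-scalar} we prove Theorems \ref{thm-obs} and \ref{thm-slab}, where the method appears in its simplest form. Sections \ref{sec-diff} and \ref{sec-bdy} establish local uniqueness for the Einstein--Euler equations. We prove Theorem \ref{thm-main} in Section \ref{sec-main}.

\section{Preliminaries}\label{sec-pre}
We fix a smooth time function $t$ with time-like gradient and $\Sigma=\{t=0\}$, see \cite{BeSa}. Causal curves are Lipschitz. We use the following standard facts, see \cite{Mi}.
\begin{itemize}
\item[(C1)] On $M$ the causal relation is closed. For compact $K$, the set $J^-(K)\cap M^+$ is compact, and any sequence of causal curves in it has, after reparametrization, a subsequence converging uniformly to a causal curve or a point.
\item[(C2)] On any spacetime the chronological relation is open. If a causal curve is not a reparametrized light-like geodesic, then its end points are joined by a time-like curve.
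\end{itemize}

\subsection{A barrier}
Let $\mcc$ be a convex open set, and let $c:[0,1]\to\mcc$ be a future pointing light-like geodesic from $x\in M^+$ to $q'$. Let $Z$ be the radial vector field of normal coordinates at $q'$, and $I^-_\mcc(q')$ the chronological past of $q'$ in $\mcc$.

\begin{lemma}\label{lm-bar}
Let $F\subset M^+$ be closed in a neighborhood of $x$, with $F\cap c=\{x\}$ and $F\cap I^-_\mcc(q')=\emptyset$. There is $d\in(0,1)$ with the following property. For any neighborhood $\mcv$ of $\dot c(0)$ in $TM$, there are $x_0\in F$, a light-like $v_0\in\mcv$ at $x_0$, and a smooth function $\Psi$ with $\Psi(x_0)=0$ and $\nabla\Psi(x_0)\in\mcv$, such that:
\begin{enumerate}
\item[(i)] $\Psi\leq0$ on $F$ near $x_0$.
\item[(ii)] At $x_0$, $\nabla\Psi$ is space-like, and $\nabla^2\Psi(v,v)>0$ for all light-like $v\neq0$ with $v\Psi=0$.
\item[(iii)] At $x_0$, we have $v_0\Psi>0$, $Z\Psi<0$ and $Zt<0$.
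\item[(iv)] If $v$ is light-like, sufficiently close to $v_0$ and based in $\{\Psi>0\}$, then $\gamma_v([0,d])\cap F=\emptyset$.
\end{enumerate}
\end{lemma}
\begin{proof}
Solve $g(\nabla\eta,\nabla\eta)=0$ near $x$, with $\eta=-\frac12g(Z,Z)$ on $\{t=t(x)\}$ and $\nabla\eta(x)=-Z(x)=\dot c(0)$. Near $x$, the set $\{\eta=0\}$ is the light cone of $q'$, and $\eta>0$ inside the cone. Thus $\eta\leq0$ on $F$. The field $X=\nabla\eta$ satisfies $\nabla_XX=0$. Take coordinates $(r,\eta,y)$ centered at $x$ with $X=\p_r$, and a small box $\mck=\{|r|,|\eta|,|y|\leq2d\}$. Put
\[
\psi=e^{Ar}-B|y|^2.
\]
Let $x_0$ maximize $\eta+\eps\psi$ on $F\cap\mck$, let $\Psi$ be $\eta+\eps\psi$ minus this maximum, and let $v_0=X(x_0)$. We will choose $A$ large, then $B$ large, then $\eps>0$ small.

Let $\psi_*\geq1$ be the maximum of $\psi$ on $F\cap\mck\cap\{\eta=0\}$. The points where it is attained satisfy $r\geq0$ and $B|y|^2\leq e^{2Ad}$. Since $F\cap c=\{x\}$, they tend to $x$ as $B\to\infty$. For fixed $B$,
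\[
0\leq-\eta(x_0)\leq\eps(\psi(x_0)-\psi_*).
\]
So every limit point of $x_0$ as $\eps\to0$ is one of these points, and $\eta(x_0)=o(\eps)$. We can therefore make $x_0$ as close to $x$ as we like, with $v_0,\nabla\Psi(x_0)\in\mcv$ and $Zt(x_0)<0$.

Now (i) is clear. On $\mck$ we have $X\Psi=\eps Ae^{Ar}>0$. Hence for $v$ near $v_0$, the curve $\gamma_v([0,d])$ stays in $\mck$ and $\Psi$ increases along it, which gives (iv). On $\{\eta=0\}$, the field $Z$ is a negative multiple of $X$. So $Z\eta=O(|\eta|)$ and $Z\Psi(x_0)=\eps Z\psi(x_0)+o(\eps)<0$. This proves (iii).

For (ii), note first that $g(\nabla\Psi,\nabla\Psi)=2\eps X\psi+O(\eps^2)>0$. Let $v$ be future pointing, light-like and of coordinate length one, with $v\Psi=0$. Then $-g(X,v)=\eps\,v\psi$. The left side is comparable to $|v-X|^2$, so $v\to X$ uniformly as $\eps\to0$. Because $\nabla^2\eta(X,\cdot)=0$, we also get $|\nabla^2\eta(v,v)|\leq C_0\eps\,v\psi$, with $C_0$ independent of $A,B,\eps$. Thus
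\[
\eps^{-1}\nabla^2\Psi(v,v)\geq(A^2-C_0A)e^{Ar}-o(1),
\]
and it suffices to take $A>C_0$.
\end{proof}

\subsection{Weighted estimates}
Fix $x_0\in M^+$ and $\Psi$ with $\Psi(x_0)=0$ satisfying (ii). We use coordinates centered at $x_0$, the first being $t-t(x_0)$. Choose $\eps_1>0$ so small that (ii) holds for $\Psi_1=\Psi-\eps_1|\cdot|^2$, and put
\[
\varphi=\Psi_1+\sigma\Psi_1^2.
\]
Here $\sigma$ is large. We work in a ball $\mathbb B$ about $x_0$ whose radius is small depending on $\sigma$, and which misses $\Sigma$ if $x_0\notin\Sigma$. In particular $d\varphi$ is as close to $d\Psi(x_0)$ as we like. For $\la\geq\sigma$, set
\[
\|w\|_k^2=\sum_{|\alpha|\leq k}\int_{\mathbb B\cap M^+}e^{2\la\varphi}|\p^\alpha w|^2,\qquad
|w|_k^2=\sum_{|\alpha|\leq k}\int_{\mathbb B\cap\Sigma}e^{2\la\varphi}|\p^\alpha w|^2.
\]
Let $|w|'_k$ be the second norm with only derivatives tangent to $\Sigma$. We write $A\ls B$ if
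\[
A\leq CB+O(e^{-c\la})\quad\text{as }\la\to\infty,
\]
where \emph{$C$ is independent of $\sigma$ and $\la$}. The constant $c>0$ and the remainder may depend on $\sigma$.

A smooth vector valued function near $x_0$, on $M^+$ or on $\Sigma$, is \emph{admissible} if it vanishes where $\Psi>0$. On its support $\varphi\leq-\frac12\eps_1|\cdot|^2$. So multiplying it by a cut-off function equal to one near $x_0$ changes all the norms by $O(e^{-c\la})$. Also, if $\|w\|_0=O(e^{-c\la})$ for one value of $\sigma$, then $w=0$ near $x_0$ in $M^+$.

We write $\mco_k(w_1,w_2,\dots)$ for a linear differential expression of order at most $k$ in the listed functions, with smooth coefficients independent of $\sigma,\la$.

\begin{lemma}\label{lm-est}
The following hold for admissible functions and $k\geq0$.
\begin{enumerate}
\item[(a)] $\la\|w\|_k\ls\|w\|_{k+1}$, and likewise for $|\cdot|$ and $|\cdot|'$.
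\item[(b)] If $X$ is a vector field with $X\Psi>0$ and $Xt>0$ at $x_0$, then $\la\|w\|_k+\la^{1/2}|w|_k\ls\|Xw\|_k$.
\item[(c)] If $A^i$ are symmetric matrices and $A^i\p_i\Psi$ is definite at $x_0$, then $\la\|w\|_k\ls\|A^i\p_iw\|_k+\la^{1/2}|w|_k$.
\item[(d)] $\|w\|_{k+1}\ls\la^{-1/2}\|\Box w\|_k+|w|_{k+1}$.
\item[(e)] Suppose $t$ is constant on the leaves of a foliation. If $A$ is an operator of order $l$ along the leaves with injective principal symbol, then $\|\p_{\rm leaf}^lw\|_k\ls\|Aw\|_k+\la\|w\|_{k+l-1}$.
\item[(f)] If $\Delta'$ is the Laplacian of a Riemannian metric on $\Sigma$, then $|w|'_{k+2}\ls(\la/\sigma)^{1/2}|\Delta'w|'_k$.
\item[(g)] Let $A_{li}$ be differential operators on $\Sigma$ of order $d_i-s_l$, where $d_i,s_l\geq0$. Suppose their matrix of principal symbols at $x_0$ is injective for every nonzero \emph{complex} covector. Then $\sum_i|w_i|'_{d_i}\ls\sum_l|\sum_iA_{li}w_i|'_{s_l}$.
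\end{enumerate}
These estimates remain true if lower order terms are added to the operators.
\end{lemma}
\begin{proof}
We may assume that the functions are real and compactly supported in $\mathbb B$. In (a)--(f) it suffices to take $k=0$. Indeed, one applies that case to $\p^\alpha w$, and uses (a) and the powers of $\la$ to absorb commutators and lower order terms.

For (a), (b) and (c), integrate $\p_i(e^{2\la\varphi}A^iw\cdot w)$. In (a) we use a vector field tangent to the level sets of $t$ on which $d\Psi$ is nonzero; it exists because $\nabla\Psi$ is space-like. In (b) the term on $\Sigma$ has a favorable sign because $Xt>0$. For (e), apply the usual elliptic estimate to $v=e^{\la\varphi}w$ on each leaf and use (a).

For (d) and (f), let $\gamma$ be $g$ or the metric of $\Delta'$. Use $\gamma$ to define $\nabla$, $\Box$ and $Y=\nabla\varphi$. For a constant $b$ we have $e^{\la\varphi}\Box w+\la bv=S_1+S_2$, where
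\[
S_1=\Box v+\la^2\gamma(Y,Y)v,\qquad S_2=-2\la Yv+\la(b-\Box\varphi)v.
\]
Integration by parts gives
\begin{equation}\label{eq-carl}
\begin{split}
\int S_1S_2={}&\la\int(2\nabla^2\varphi-b\gamma)(\nabla v,\nabla v)\\
&+\la^3\int\big(2\nabla^2\varphi(Y,Y)+b\gamma(Y,Y)\big)v^2+O_\sigma(\la)\int|v||\p v|.
\end{split}
\end{equation}
In case (d) there are also terms on $\Sigma$, which are $\ls\la|w|_1^2$. At $x_0$ we have $\nabla^2\varphi=\nabla^2\Psi_1+2\sigma\,d\Psi^2$.

In case (d), by (ii) this form is positive on all light-like vectors for some $\sigma=\sigma_0$. Finsler's lemma says that a quadratic form which is positive on the nonzero null vectors of $g$ becomes positive definite after adding a multiple of $g$. So there is a fixed $b$ such that $2\nabla^2\varphi-bg$ is positive definite at $x_0$, uniformly for $\sigma\geq\sigma_0$. The coefficient of $v^2$ in \eqref{eq-carl} tends to infinity with $\sigma$, since $g(Y,Y)\neq0$. These bounds persist on $\mathbb B$, and $2S_1S_2\leq(S_1+S_2)^2$ gives (d).

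In case (f), take $b=-\sigma\gamma(Y,Y)(x_0)$. Both coefficients in \eqref{eq-carl} are then bounded below by a fixed positive multiple of $\sigma$. So $(\sigma\la)^{1/2}|w|'_1\ls|\Delta'w|'_0$. As in (e), $|w|'_2\ls|\Delta'w|'_0+\la|w|'_1$, and (f) follows.

For (g), by (a) the norm $|w|'_k$ is equivalent to $\|(|\xi|+\la)^k\hat v\|_{L^2}$. Conjugation by $e^{\la\varphi}$ replaces $\p$ with $\p-\la\,d\varphi$. Freeze $d\varphi$ and the coefficients at $x_0$, and drop lower order terms. For small $\mathbb B$ and large $\la$, the error is a small multiple of the left side. The frozen estimate follows from Plancherel's theorem and homogeneity, because $\zeta=i\xi-\la\,d\varphi(x_0)|_{T\Sigma}$ has length comparable to $|\xi|+\la$.
\end{proof}

Now let $x_0\in\Sigma$. A \emph{beam} is a future pointing light-like field $X=\nabla\eta$ near $x_0$ with $X\Psi(x_0)>0$. Let $\bn$ be the future unit normal to the level sets of $t$. We write
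\[
X=E\ell,\qquad\ell=\bn+N,\qquad\bar\ell=\bn-N,
\]
where $E>0$ and $N\perp\bn$ is a unit vector. Let $\p_S$ and $\Delta_S$ denote derivatives and the Laplacian along the surfaces $S$ on which $t$ and $\eta$ are constant. Then
\begin{equation}\label{eq-box}
\Box w=\Delta_Sw-\bar\ell\,\ell w+\mco_1(w).
\end{equation}

\begin{lemma}\label{lm-ray}
Let $X$ be a beam. Suppose $w,z,h$ are admissible and
\begin{gather*}
Xw=\mco_0(h),\qquad z=\Box w+\mco_1(h),\\
Xz=-2(\nabla^aX^b)\nabla_a\nabla_bw+\mco_0(z)+\mco_1(w,h).
\end{gather*}
Then $|z|_k\ls\la^{-1/2}\|h\|_{k+1}$.
\end{lemma}
\begin{proof}
Lemma \ref{lm-est}(b) gives $\la\|w\|_{k+1}\ls\|h\|_{k+1}$. By \eqref{eq-box}, $\Delta_Sw=z+\mco_1(w,h)$. So part (e) gives $\|\p_S^2w\|_k\ls\|z\|_k+\|h\|_{k+1}$.

The tensor $\nabla^aX^b$ is symmetric and annihilates $X$. It therefore lies in $X^\perp\otimes X^\perp$, where $X^\perp=TS\oplus\mathbb RX$. Hence
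\[
(\nabla^aX^b)\nabla_a\nabla_bw=\mco_0(\p_S^2w)+\mco_1(w,Xw).
\]
Using (b) again, we get $\la\|z\|_k+\la^{1/2}|z|_k\ls\|z\|_k+\|h\|_{k+1}$.
\end{proof}

\section{The light ray transform of scalar waves}\label{sec-scalar}
\begin{prop}\label{prop-scalar}
Let $f\in C^\infty(M^+)$ satisfy $Pf=0$, and let $q\in I^+(\Sigma)$. Suppose that $f$ vanishes near $q$ and on $I^-(q)\cap M^+$, and that $Lf(v)=0$ for $v$ based near $q$. Then $\supp f\cap J^-(q)=\emptyset$.
\end{prop}
\begin{proof}
Otherwise, by (C2), some past pointing light-like geodesic from $q$ meets $F=\supp f$. Let $x$ be the first point where it does. Apply Lemma \ref{lm-bar} with $q'$ on this geodesic, between $x$ and $q$ and close to $x$. Then $f$ is admissible at $x_0$. Since $\Box f=\mco_1(f)$, Lemma \ref{lm-est}(d) gives
\begin{equation}\label{eq-sc}
\|f\|_1\ls|f|_1.
\end{equation}
We show that $|f|_1\ls0$. Then $f=0$ near $x_0$, which contradicts $x_0\in F$. There is nothing to show unless $x_0\in\Sigma$.

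If $\mcv$ is small, the geodesics in (iv) avoid $F$ until they arrive near $q$. Indeed, after the parameter value $d$ they stay near the compact segment from $c(d)$ to $q$. Thus $Lf(v)=0$ for $v$ as in (iv) based in $M^+$.

Let $X$ be a beam with $X(x_0)$ close to $v_0$, and put $w(y)=Lf(X(y))$. Then $w$ is admissible, $Xw=f$, and $w=0$ on $\Sigma$. The function $z=\Box w$ satisfies
\[
Xz=\Box f-2(\nabla^aX^b)\nabla_a\nabla_bw+\mco_1(w).
\]
So Lemma \ref{lm-ray} and \eqref{eq-sc} give $|z|_0\ls\la^{-1/2}|f|_1$. On $\Sigma$ we have $\Delta_Sw=0$ and $\p w=\mco_0(f)$. By \eqref{eq-box}, $z=-E^{-1}\bar\ell f+\mco_0(f)$ there. Hence
\[
|\bar\ell f|_0\ls\la^{-1/2}|f|_1.
\]
As $n\geq2$, any open subset of the light cone spans $T_{x_0}M$. We can therefore choose $n+1$ such beams whose vectors $\bar\ell$ form a basis. This gives $|f|_1\ls\la^{-1/2}|f|_1$, so $|f|_1\ls0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-obs}]
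Differentiating $Lf$ along the geodesic flow shows that $f=0$ near $\mu$. The set of $s\in[0,1]$ with $J^-(\mu(s))\cap\supp f=\emptyset$ is an interval containing $0$. It is open by (C1). If it contains $[0,s_*)$ with $s_*>0$, then $f=0$ on $I^-(\mu(s_*))\cap M^+$ by (C2), so it contains $s_*$ by Proposition \ref{prop-scalar}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-slab}]
The integral curves of $\bn$ define a diffeomorphism $q:\Sigma\to\Sigma'$ with $q(y)\in I^+(y)$. Let $F$ be the part of $\supp f$ in the closed slab between $\Sigma$ and $\Sigma'$. It is compact by finite speed of propagation. Let $\mathcal A$ be the set of $y\in\Sigma$ such that $F$ misses both $J^+(y)$ and $J^-(q(y))$. Its complement is compact by (C1), so $\mathcal A$ is open and nonempty.

Let $y\in\overline{\mathcal A}$. Then $F$ misses $I^+(y)$ and $I^-(q(y))$. So the Cauchy data of $f$ vanish near $q(y)$ and near $y$, and $f$ vanishes near both points. Proposition \ref{prop-scalar} and its time reverse give $y\in\mathcal A$. Since $\Sigma$ is connected, $\mathcal A=\Sigma$ and $f=0$.
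\end{proof}

\section{The difference of two cosmological models}\label{sec-diff}
We consider two models and drop the index $1$. Given points $q'\in M$, $q_2'\in M_2$ and a linear isometry $I$ between their tangent spaces preserving time orientation, put
\[
\Phi=\exp_{q_2'}\circ\,I\circ\exp_{q'}^{-1}.
\]
We suppose that $\Phi$ is a local diffeomorphism on a star-shaped normal neighborhood $\Omega$ of $q'$, and mark pull-backs by $\Phi$ with a tilde. The metrics $g$ and $\tilde g$ have the same normal coordinates $y^a$ and the same radial field $Z$. Radial parallel transport of a time oriented orthonormal basis at $q'$ gives coframes $\theta,\tilde\theta$, with connection forms $\omega,\tilde\omega$. Let
\[
\Theta=(\tilde\theta-\theta,\ \tilde\omega-\omega),\qquad\Pi=g+u\otimes u,\qquad m=\rho+p.
\]

\begin{prop}\label{prop-local}
Let $x_0\in\Omega\cap M^+$, let $v_0$ be a future pointing light-like vector at $x_0$, and let $\Psi(x_0)=0$. Suppose that (ii) and (iii) of Lemma \ref{lm-bar} hold, that $\Theta$ is admissible, and that
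\begin{equation}\label{eq-ac}
(u\Psi)^2>p'\,\Pi(d\Psi,d\Psi)\quad\text{at }x_0.
\end{equation}
If $x_0\in\Sigma$, suppose also that $\Phi(x_0)\in\Sigma_2$ and
\begin{equation}\label{eq-data}
\mce_2(d\Phi\,v)=\mce(v)
\end{equation}
for all light-like $v$ near $v_0$ based in $M^+\cap\{\Psi>0\}$. Then $\Theta=0$ near $x_0$ in $M^+$.
\end{prop}

The proof occupies this section and the next. For a pair of tensors $B,\tilde B$, let $\delta B$ be the tensor whose components in the frame $\theta$ are the components of $\tilde B$ in $\tilde\theta$ minus those of $B$ in $\theta$. Thus $\delta$ commutes with contractions. Writing covariant derivatives in the two frames gives
\begin{equation}\label{eq-rule}
\delta(\nabla B)=\nabla\delta B+\mco_0(\Theta),\qquad\delta(B'\otimes B)=B'\otimes\delta B+\mco_0(\delta B').
\end{equation}
By Taylor's formula, $\delta$ of a smooth function of the components of $B$ is $\mco_0(\delta B)$. The coefficients in these expressions may depend on both models.

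Let $R(X,Y,X',Y')=g(\nabla^2_{X,Y}X'-\nabla^2_{Y,X}X',Y')$ be the curvature tensor. Our unknowns are $\Theta$ and
\[
\mcr=\delta R,\qquad D_c=\delta(\nabla_c\rho),\qquad K_{cb}=\delta(\nabla_cu_b),\qquad U_c=(D_c,K_{c\,\cdot}).
\]
Since $m>0$, the vector $u$ spans a simple eigenspace of the right side of \eqref{eq-ein}, with eigenvalue $-\rho$. So $(\rho,u)$ is a smooth function of $\Ric$. Hence all these differences are admissible, and
\begin{equation}\label{eq-low}
(\delta\rho,\delta u)=\mco_0(\mcr),\qquad\nabla(\delta\rho,\delta u)=U+\mco_0(\Theta).
\end{equation}

We have $\omega(Z)=0$ and $\theta^a(Z)=y^a$. The structure equations then give $\mathcal L_Z\theta^a=dy^a+y^b\omega^a{}_b$ and $\mathcal L_Z\omega^a{}_b=R^a{}_{bcd}y^c\theta^d$, and the same holds for $\tilde g$. Therefore $Z\Theta=\mco_0(\Theta,\mcr)$. Lemma \ref{lm-est}(b), applied to $-Z$, gives
\begin{equation}\label{eq-theta}
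\la\|\Theta\|_3+\la^{1/2}|\Theta|_3\ls\|\mcr\|_3.
\end{equation}

By the Bianchi identities, $\Box R$ is a sum of terms linear in $\nabla^2\Ric$ and terms quadratic in $R$. With \eqref{eq-ein} this yields
\begin{equation}\label{eq-wave}
\delta(\Box R),\ \Box\mcr=\mco_0(\mcr)+\mco_1(U,\Theta).
\end{equation}

The Euler equations, which follow from \eqref{eq-ein}, are
\begin{equation}\label{eq-euler}
u\rho+m\dv u=0,\qquad m\nabla_uu+p'\,\Pi\nabla\rho=0.
\end{equation}
They can be written as $\sA^a(\nabla_a\rho,\nabla_au)=0$, where $\sA(\xi)=\xi_a\sA^a$ acts on a scalar $r$ and a covector $\kappa$ by
\[
\sA(\xi)(r,\kappa)=\big(\xi(u)r+m\Pi(\xi,\kappa),\ m\xi(u)\kappa+p'r\,\Pi\xi\big).
\]
This map is invertible if $\xi(u)^2>p'\Pi(\xi,\xi)$, and in particular for $\xi=dt$. Taking differences of the equations and of their covariant derivatives, we get
\begin{equation}\label{eq-U}
\sA^aU_a=\mco_0(\delta\rho,\delta u),\qquad\sA^a\nabla_aU_c=\mco_0(U,\mcr,\Theta).
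\end{equation}

\begin{lemma}\label{lm-bulk}
Let $\mcb=|\mcr|_3+|U|_4$. Then
\[
\|\mcr\|_3+\|U\|_3+\la\|\Theta\|_3+\la^{1/2}|\Theta|_3\ls\mcb.
\]
\end{lemma}
\begin{proof}
Put $\mathcal N=\|\mcr\|_3+|U|_4$. It suffices to prove $\|U\|_3\ls\mathcal N$. Indeed, \eqref{eq-theta}, \eqref{eq-wave} and Lemma \ref{lm-est}(d) then give $\|\mcr\|_3\ls\la^{-1/2}\mathcal N+|\mcr|_3$, and the lemma follows.

Suppose $0<p'<1$. Multiply the first component of $\sA$ by $p'/m$. The result is symmetric when covectors carry the positive inner product $g+2u\otimes u$, and it is definite at $\xi=d\Psi$ by \eqref{eq-ac}. Lemma \ref{lm-est}(c) and \eqref{eq-U} give $\la\|U\|_3\ls\|\mcr\|_3+\la^{1/2}|U|_3\ls\mathcal N$.

Suppose $p\equiv0$. Differentiating $\nabla_uu=0$ gives $\nabla_uK=\mco_0(K,\mcr,\Theta)$. As $u\Psi\neq0$, Lemma \ref{lm-est}(c) gives $\la\|K\|_3\ls\mathcal N$. Regard $u$ also as a one-form, and let $\mcd=(D,\delta\nabla\dv u,\delta\nabla du)$. Differentiating the identities
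\[
u\rho=-\rho\dv u,\quad u(\dv u)=-\nabla_au^b\nabla_bu^a-\tfrac12\rho+\Lambda,\quad\mathcal L_u\,du=0,
\]
we find $\nabla_u\mcd=\mco_0(\mcd,\mcr,\Theta)+\mco_1(K)$. Also $|\mcd|_3\ls|U|_4+|\Theta|_3\ls\mathcal N$. So (c) gives
\[
\la\|\mcd\|_3\ls\|K\|_4+\la^{1/2}\mathcal N.
\]
The Ricci identity gives
\[
\nabla_cK_{ab}-\nabla_aK_{cb}=\mco_0(\mcr,\Theta),\qquad\nabla^aK_{ab}=\mco_0(\mcd,\mcr,\Theta).
\]
Eliminate $\p_tK$ from this system using the equation for $\nabla_uK$. The resulting system on the level sets of $t$ is elliptic: a real $\xi\neq0$ with $\xi(u)=0$ is space-like, so $\xi_cK_{ab}=\xi_aK_{cb}$ and $\xi^aK_{ab}=0$ force $K=0$. By Lemma \ref{lm-est}(e), $\|K\|_4\ls\|\mcd\|_3+\mathcal N$. Hence $\|\mcd\|_3\ls\mathcal N$, and $\|U\|_3\ls\mathcal N$.
\end{proof}

If $x_0\notin\Sigma$, then $\mcb=0$ and Proposition \ref{prop-local} follows.

\section{Estimates on the surface of last scattering}\label{sec-bdy}
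We now assume $x_0\in\Sigma$, and use the measurements to prove $\mcb\ls\sigma^{-1/2}\mcb$. Lemmas \ref{lm-bulk} and \ref{lm-est}(a), with \eqref{eq-low} and \eqref{eq-wave}, give
\begin{equation}\label{eq-neg}
|\mcr|_2+|\Box\mcr|_2+|U|_3+|\Theta|_3+|(\delta\rho,\delta u)|_4\ls\la^{-1/2}\mcb.
\end{equation}
For functions on $\Sigma$, we write $w_1\equiv_kw_2$ if $|w_1-w_2|'_k\ls\la^{-1/2}\mcb$. The letters $e,e'$ denote vector fields tangent to $\Sigma$. We write $u=\beta(\bn+V)$, with $V\perp\bn$ and $|V|<1$.

\subsection{The equation given by one beam}
Let $N_0\in T_{x_0}\Sigma$ be a unit vector such that the direction of $\bn+N_0$ is close to that of $v_0$. Solve the Hamilton--Jacobi equation $\beta(|d\eta|-V\eta)=1$ on $\Sigma$ near $x_0$, with gradient at $x_0$ a positive multiple of $N_0$. This is possible because the Hamiltonian is homogeneous and nonzero, so its derivative in $d\eta$ does not vanish. Extending $\eta$ by the eikonal equation gives a beam $X$ with $N(x_0)=N_0$ and $\mce(X)=1$.

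Take a small hypersurface transversal to $X$, through a point slightly to the future of $x_0$ on the same ray. Near it $\Psi>0$ and $\tilde g=g$. Starting there with the data of $\eta$, solve the eikonal equation of $\tilde g$ by characteristics. The two families of rays agree as long as they stay in $M^+\cap\{\Psi>0\}$. By continuity their Jacobians agree at $x_0$, so the solution $\tilde\eta$ is smooth near $x_0$. Let $\tilde X$ be its $\tilde g$-gradient. Then $\delta X$ is admissible. Since $\mce_2$ is constant along geodesics, \eqref{eq-data} gives
\begin{equation}\label{eq-unit}
g(u,X)=-1\ \text{ on }\{\rho=\rho_*\},\qquad\tilde g(\tilde u,\tilde X)=-1\ \text{ on }\{\tilde\rho=\rho_*\}
\end{equation}
near $x_0$. This is the only use of \eqref{eq-data}.

Let $H=\delta(\nabla X)$, a symmetric two-tensor. The Riccati equation $\nabla_X\nabla X+(\nabla X)^2+R(\cdot,X,X,\cdot)=0$ and \eqref{eq-rule} give
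\begin{equation}\label{eq-ric}
\nabla_XH=-\mcr(\cdot,X,X,\cdot)+\mco_0(H,\delta X,\Theta),\qquad\nabla\delta X=H+\mco_0(\Theta).
\end{equation}
By Lemma \ref{lm-est}(a), (b) and Lemma \ref{lm-bulk},
\begin{equation}\label{eq-H}
\|H\|_3+\|\delta X\|_4\ls\la^{-1}\mcb,\qquad|H|_3+|\delta X|_4\ls\la^{-1/2}\mcb.
\end{equation}

For any unit vector $N\in T\Sigma$, with $\ell=\bn+N$, define
\begin{equation}\label{eq-Q}
\begin{gathered}
G(\ell)=\ell^a\ell^b\nabla_au_b/(\bn\rho),\\
Q(N)(e,e')=-(\nabla_eK)(e',\ell)+G(\ell)(\nabla_eD)(e')+\mcr(u,e,\ell,e').
\end{gathered}
\end{equation}
We regard $Q$ as a section of the finite rank bundle over $\Sigma$ whose fiber consists of the restrictions to the unit sphere of polynomials in $N$ of degree at most two, with values in bilinear forms on $T\Sigma$. Note that $Q$ does not depend on the beam. Put
\[
R_0=\nabla_u\mcr,\qquad R_1=\nabla_\bn R_0.
\]

\begin{lemma}\label{lm-beam}
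With $N,\ell,\Delta_S$ those of the beam $X$, we have
\begin{equation}\label{eq-beam}
(\Delta_SQ)(N)(e,e')+(R_1-\nabla_NR_0)(e,\ell,\ell,e')\equiv_10.
\end{equation}
\end{lemma}
\begin{proof}
We first apply Lemma \ref{lm-ray}. For any tensor $B$,
\[
\nabla_X\Box B=\Box\nabla_XB-2(\nabla^aX^b)\nabla_a\nabla_bB+\cdots,
\]
where the omitted terms are polynomial in $X,\nabla^2X,R,\nabla R,B,\nabla B$. Take $B=\nabla X$. By the Riccati equation, $\Box\nabla_XB$ is a polynomial in $X$, $\nabla X$, $\nabla^2X$, $\Box\nabla X$, $R$, $\nabla R$ and $\Box R$. Now take differences, using \eqref{eq-rule} and \eqref{eq-wave}. We find that
\[
w=H,\qquad z=\delta(\Box\nabla X),\qquad h=(H,\delta X,\mcr,U,\Theta)
\]
satisfy the hypotheses of Lemma \ref{lm-ray}. As $\|h\|_3\ls\mcb$, we get $|z|_2\ls\la^{-1/2}\mcb$. By \eqref{eq-box} and \eqref{eq-ric},
\[
z=\Delta_SH+E(\nabla_{\bar\ell}\mcr)(\cdot,\ell,\ell,\cdot)+\mco_0(\mcr)+\mco_1(H,\delta X,\Theta).
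\]
The norm $|z|_2$ includes transversal derivatives, so we may apply $\nabla_u$. With \eqref{eq-neg} and \eqref{eq-H}, this gives
\begin{equation}\label{eq-john}
\Delta_S\nabla_uH+E(R_1-\nabla_NR_0)(\cdot,\ell,\ell,\cdot)\equiv_10.
\end{equation}

Next we compute $\nabla_uH$ on $T\Sigma$ from \eqref{eq-unit}. Consider
\[
\alpha=\nabla\big(g(u,X)\big)-\Gamma\nabla\rho,\qquad\Gamma=X^aX^b\nabla_au_b/(X\rho).
\]
On $\Sigma$ we have $\Gamma=EG(\ell)$. The form $\alpha$ annihilates $X$ and $T\Sigma$, so it vanishes on $\Sigma$. Likewise $\tilde\alpha$ vanishes on $\{\tilde\rho=\rho_*\}$, so it is a smooth multiple of $\tilde\rho-\rho_*$. Thus $\delta\alpha=\mco_0(\delta\rho)$ on $\Sigma$. Evaluating this on $e$ and using $e\rho=0$, we obtain
\[
H(e,u)=-K(e,X)+\Gamma D(e)+(\delta\Gamma)D(e)+\mco_0(\delta\rho,\delta u,\delta X).
\]
Here $\delta\Gamma=\mco_0(U,\delta X)$. When $(\delta\Gamma)D(e)$ is differentiated at most four times, each term has one factor carrying at most two derivatives, and we bound the other factor by a constant. So $(\delta\Gamma)D(e)\equiv_40$, and
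\[
H(e,u)\equiv_4E\big(-K(e,\ell)+G(\ell)D(e)\big).
\]
The Ricci identity for $X$ gives
\[
(\nabla_uH)(e,e')=(\nabla_eH)(u,e')+\mcr(u,e,X,e')+\mco_0(\delta X,\Theta).
\]
Since $H,U\equiv_30$, the last two formulas give $(\nabla_uH)(e,e')\equiv_3EQ(N)(e,e')$. Substitute this into \eqref{eq-john}. The terms $\mco_1(Q)$ that arise are $\equiv_10$ by \eqref{eq-neg}, and we get \eqref{eq-beam}.
\end{proof}

\subsection{The derivative of the curvature along the fluid}
We use finitely many beams as above. We choose their directions $N_j\in T_{x_0}\Sigma$ so that a polynomial of degree at most four which vanishes at all $N_j$ vanishes on the unit sphere. Such points exist in every open subset of the sphere.

Let $\nu$ be the conormal of $\Sigma$ with $\nu(\bn)=1$. We extend covectors on $\Sigma$ by zero on $\bn$. Regarding curvature tensors as two-forms in their first pair of indices, we split the covariant exterior derivative as $d^\nabla=d_\Sigma+\nu\wedge\nabla_\bn$. The Bianchi identity gives $d^\nabla\mcr=\mco_0(\Theta)$. By \eqref{eq-ein}, the Ricci contraction satisfies $\tr\mcr=\mco_0(\delta\rho,\delta u)$. Apply $\nabla_u$ and $\nabla_\bn\nabla_u$ to these equations, and use $\nabla_\bn R_1=\Delta_\Sigma R_0-\nabla_u\Box\mcr+\mco_2(\mcr)$. By \eqref{eq-neg}, we get
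\begin{equation}\label{eq-bian}
\begin{gathered}
d_\Sigma R_0+\nu\wedge R_1\equiv_10,\qquad d_\Sigma R_1+\nu\wedge\Delta_\Sigma R_0\equiv_00,\\
\tr R_0\equiv_20,\qquad\tr R_1\equiv_10.
\end{gathered}
\end{equation}

We need one algebraic fact at $x_0$. Let $\mathbb S=\{N\in\mathbb C\otimes T_{x_0}\Sigma:g(N,N)=1\}$, where $g$ is extended bilinearly.

\begin{lemma}\label{lm-alg}
Let $k\neq0$ be a complex null covector, and let $C$ be a complex algebraic curvature tensor with $\tr C=0$ and $k\wedge C=0$. Suppose $C(e,\ell,\ell,e')=0$ for all $e,e'\in T_{x_0}\Sigma$ and all $\ell\in\bn+\mathbb S$ with $k(\ell)=0$. Then $C=0$.
\end{lemma}
\begin{proof}
Since $\ell$ and $T\Sigma$ span, antisymmetry gives $C(\cdot,\ell,\ell,\cdot)=0$ for these $\ell$. The null vectors of $\ker k$ form two planes through $k^\sharp$. Each plane is its own orthogonal complement and $\bn$ is not null, so $\nu$ vanishes identically on neither. Hence $\ker k$ has a basis $k^\sharp,\ell_1,\ell_2$ with $\ell_i\in\bn+\mathbb S$ and $g(\ell_1,\ell_2)\neq0$. Complete it to a basis of the tangent space by a null vector $k'$ orthogonal to $\ell_1,\ell_2$.

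The equation $k\wedge C=0$ says that $C(Y,Y',\cdot,\cdot)=0$ for $Y,Y'\in\ker k$. So $C$ is determined by the symmetric form $b=C(k',\cdot,\cdot,k')$ on $\ker k$. From $(\tr C)(k',Y)=0$ for $Y\in\ker k$ we get $b(k^\sharp,\cdot)=0$. From $(\tr C)(k',k')=0$ we get $b(\ell_1,\ell_2)=0$. Finally $b(\ell_i,\ell_i)=0$ by hypothesis.
\end{proof}

\begin{lemma}\label{lm-dot}
$|Q|'_3+|R_0|'_2+|R_1|'_1\ls\la^{-1/2}\mcb$.
\end{lemma}
\begin{proof}
We apply Lemma \ref{lm-est}(g) to \eqref{eq-bian} and the equations \eqref{eq-beam} of our beams. The unknowns $Q,R_0,R_1$ have $d_i=3,2,1$, and $s_l$ is the subscript of $\equiv$. We must check that the symbol is injective.

Replace tangential derivatives by a complex covector $\zeta\neq0$ on $\Sigma$, and let $\tau$ be either root of $\tau^2=g(\zeta,\zeta)$. An element $(Q,R_0,R_1)$ of the kernel has trace free $R_0,R_1$ and satisfies
\begin{gather}
\zeta\wedge R_0+\nu\wedge R_1=0,\qquad\zeta\wedge R_1+\tau^2\nu\wedge R_0=0,\label{eq-s1}\\
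(\tau^2-\zeta(N)^2)Q(N)(e,e')+(R_1-\zeta(N)R_0)(e,\ell,\ell,e')=0\label{eq-s2}
\end{gather}
for $N=N_j$ and $\ell=\bn+N$. The last equation has degree at most four in $N$. So it holds on the real unit sphere, and hence on the irreducible quadric $\mathbb S$.

Put $k=\zeta+\tau\nu$ and $C=R_1+\tau R_0$. Then $k$ is null, and $k\wedge C=0$ by \eqref{eq-s1}. If $k(\ell)=\tau+\zeta(N)=0$, then \eqref{eq-s2} reads $C(e,\ell,\ell,e')=0$. Lemma \ref{lm-alg} gives $R_1+\tau R_0=0$ for both roots $\tau$.

If $\tau\neq0$, it follows that $R_0=R_1=0$. If $\tau=0$, it follows that $R_1=0$, and then $\zeta\wedge R_0=0$. In this case we can divide \eqref{eq-s2} by $\zeta(N)$ on $\mathbb S$, which gives $R_0(e,\ell,\ell,e')=-\zeta(N)Q(N)(e,e')$. Lemma \ref{lm-alg} with $k=\zeta$ now gives $R_0=0$. In both cases \eqref{eq-s2} gives $Q=0$, since $\zeta(N)$ is not constant on $\mathbb S$.
\end{proof}

\subsection{The Cauchy data}
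Lemma \ref{lm-dot} controls the derivative of $\mcr$ along the fluid. The wave equation then becomes an elliptic equation for $\mcr$ on $\Sigma$. To recover the fluid variables, we also need to separate the Doppler shift from the effect of displacing $\Sigma$.

\begin{lemma}\label{lm-dop}
At a point of $\Sigma$, let $r$ be a scalar and $\kappa$ a covector with $\kappa(u)=0$. If $\kappa(\ell)=rG(\ell)$ for all $\ell=\bn+N$ with $|N|=1$, then $r=0$ and $\kappa=0$.
\end{lemma}
\begin{proof}
If $r=0$, then $\kappa=0$. Otherwise we may take $r=1$. Then $\ell^a\ell^b\nabla_au_b=\kappa(\ell)\,d\rho(\ell)$ on the light cone, so
\[
\nabla_au_b+\nabla_bu_a=\kappa_a\nabla_b\rho+\kappa_b\nabla_a\rho+c\,g_{ab}
\]
for some $c$. Contracting with $u^au^b$ gives $c=0$. Contracting with $u^a$ and with $g^{ab}$ then gives $\nabla_uu=(u\rho)\kappa$ and $\dv u=\kappa(\nabla\rho)$. Hence $(u\rho)\dv u=g(\nabla_uu,\nabla\rho)$. By \eqref{eq-euler}, this means $(u\rho)^2=p'\Pi(d\rho,d\rho)$. That is impossible, because $\nabla\rho$ is time-like on $\Sigma$ and $p'<1$.
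\end{proof}

\begin{proof}[Proof of Proposition \ref{prop-local} for $x_0\in\Sigma$]
We have $\nabla_\bn\mcr=\beta^{-1}R_0-\nabla_V\mcr$. Using this twice,
\[
\Box\mcr=(\Delta_\Sigma-\nabla_V\nabla_V)\mcr-\beta^{-1}(R_1-\nabla_VR_0)+\mco_1(\mcr).
\]
So $(\Delta_\Sigma-\nabla_V\nabla_V)\mcr\equiv_10$, by \eqref{eq-neg} and Lemma \ref{lm-dot}. Since $|V|<1$, this operator is a Riemannian Laplacian up to lower order terms. Lemma \ref{lm-est}(f) gives $|\mcr|'_3\ls\sigma^{-1/2}\mcb$. The first normal derivative of $\mcr$ is expressed through $R_0$ and tangential derivatives, and the higher ones through $\Box\mcr$. As $\la\geq\sigma$, we conclude that
\begin{equation}\label{eq-R}
|\mcr|_3\ls\sigma^{-1/2}\mcb.
\end{equation}

By \eqref{eq-Q}, Lemma \ref{lm-dot} and \eqref{eq-R}, the polynomial
\[
N\mapsto(\nabla_eK)(e',\ell)-G(\ell)(\nabla_eD)(e')
\]
has $|\cdot|'_3$ norm $\ls\sigma^{-1/2}\mcb$. From $u^b\nabla_cu_b=0$ we get $K(e',u)=\mco_0(\delta u)$, so $(\nabla_eK)(e',u)\equiv_30$. Lemma \ref{lm-dop} now gives $|U(e')|'_4\ls\sigma^{-1/2}\mcb$ for every tangential $e'$.

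Because $\sA(\nu)$ is invertible, the first equation in \eqref{eq-U} gives the same bound for $U(\bn)$. The second expresses the normal derivatives of $U$, so
\[
|U|_4\ls|U|'_4+|\mcr|_3+|\Theta|_3\ls\sigma^{-1/2}\mcb.
\]
We have shown $\mcb\leq C\sigma^{-1/2}\mcb+O(e^{-c\la})$ with $C$ independent of $\sigma$. Fixing $\sigma$ large gives $\mcb=O(e^{-c\la})$. By Lemma \ref{lm-bulk}, $\|\Theta\|_0$ is exponentially small as well, so $\Theta=0$ near $x_0$ in $M^+$.
\end{proof}

\section{Proof of Theorem \ref{thm-main}}\label{sec-main}
Consider the germs of time orientation preserving local isometries from $M_1^+$ to $M_2^+$, as manifolds with boundary, with the usual topology of germs. This space is Hausdorff, because an isometry of a connected manifold is determined by any one of its germs. The source and target maps $\pi_1,\pi_2$ are local homeomorphisms, and they induce the same Lorentzian metric. The germs of $\iota$ form an open copy of $\mcu_1$, which contains a lift $\hat\mu$ of the observer. Let $\mcy$ be the component containing it. Lifts of curves through $\pi_j$ with a given initial point are unique. If a compact curve lifts, then so do all uniformly close curves, from nearby initial points.

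\begin{prop}\label{prop-lift}
For every $s\in[0,1]$, every past pointing causal curve in $M_1^+$ from $\mu_1(s)$ lifts to a curve in $\mcy$ from $\hat\mu(s)$.
\end{prop}
\begin{proof}
The set of $s$ with this property is an interval containing $0$. It is open by (C1), because curves close to a limit curve that lifts also lift. Suppose it contains $[0,s_*)$ with $s_*>0$. We show that it contains $s_*$.

A point of $I^-(\hat\mu(s_*))\subset\mcy$ lies in $I^-(\hat\mu(s))$ for some $s<s_*$. By concatenating curves, we obtain:
\begin{itemize}
\item[($*$)] If $y\in I^-(\hat\mu(s_*))$, then all past pointing causal curves in $M_1^+$ from $\pi_1(y)$ lift from $y$.
\end{itemize}
Suppose a past pointing causal curve $\gamma$ from $\mu_1(s_*)$ does not lift. Shorten it so that it lifts except at its end point $x$. By ($*$), the lift does not enter $I^-(\hat\mu(s_*))$. By (C2), $\gamma$ is a light-like geodesic.

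The initial vector $v$ of $\gamma$ is a limit of past pointing light-like vectors $v_i$ at $\mu_1(s_i)$, with $s_i<s_*$. Their geodesics lift down to $\Sigma_1$. So the geodesics of $v_i$ and $d\iota\,v_i$ reach $\Sigma_1$ and $\Sigma_2$ at the same parameter value. By continuity, the same is true of $v$ and $d\iota\,v$.

Choose $q'\neq x$ on $\gamma$ so that the segment $c$ from $x$ to $q'$ lies in a convex set $\mcc$. Let $\hat q'$ be the corresponding point of the lift, and use the differential of this germ to define $\Phi$ as in Section \ref{sec-diff}. By the preceding paragraph, $\Phi$ is defined near $c$, $\Phi(x)\in M_2^+$, and $\Phi(x)\in\Sigma_2$ if and only if $x\in\Sigma_1$.

If a radial geodesic from $q'$ lifts from $\hat q'$, then so do its neighbors in $M_1^+$, and $\pi_2$ maps the lifts to geodesics. Hence the lift consists of germs of $\Phi$, and $\Theta=0$ near this geodesic in $M_1^+$. This applies to all compact parts of $c\setminus\{x\}$. In particular $d\Phi(x)$ is an isometry by continuity, and $\Phi$ is a local diffeomorphism on a star-shaped neighborhood $\Omega$ of $q'$ containing $c$. It also applies to the past pointing time-like geodesics from $q'$ in $M_1^+$. Indeed, their lifts enter $I^-(\hat\mu(s_*))$ at once by (C2), and then continue by ($*$).

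Let $F$ be the support of $\Theta$ in $\Omega\cap M_1^+$. We have shown that $F$ misses $c\setminus\{x\}$ and $I^-_\mcc(q')$. If $x\notin F$, then near $x$ in $M_1^+$ the map $\Phi$ is an isometry and preserves $\rho$. It therefore maps $\Sigma_1$ to $\Sigma_2$, and its germs lift $\gamma$ up to $x$. This is excluded, so $x\in F$.

Apply Lemma \ref{lm-bar} with $\mcv$ small. We check the hypotheses of Proposition \ref{prop-local}. By (i), $\Theta$ is admissible. Condition \eqref{eq-ac} holds because $\nabla\Psi(x_0)$ is close to a fixed light-like vector and $p'<1$. If $x_0\in\Sigma_1$, then $x\in\Sigma_1$ since $\mcv$ is small, and $\tilde\rho(x_0)=\rho_*$ gives $\Phi(x_0)\in\Sigma_2$.

It remains to check \eqref{eq-data}. By \eqref{eq-ein}, $\iota$ preserves $u$, so equality of temperatures means $\mce_2\circ d\iota=\mce_1$ over $\mcu_1$. A light-like geodesic with initial vector near $\dot c(d)$ has a lift close to that of $\gamma$. This lift starts at a germ of $\Phi$ and ends at a germ of $\iota$. Since $\mce_1,\mce_2$ are constant along geodesics, \eqref{eq-data} holds near $\dot c(d)$. For $v$ as in (iv) based in $M_1^+$, the map $\Phi$ is an isometry near $\gamma_v([0,d])$ in $M_1^+$, and $\dot\gamma_v(d)$ is near $\dot c(d)$. So \eqref{eq-data} holds for $v$.

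Proposition \ref{prop-local} now gives $x_0\notin F$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Inverting germs exchanges the two models, so Proposition \ref{prop-lift} also holds for $\pi_2$. Let $\mcp=I^-(\hat\mu(1))\subset\mcy$. This is a connected open set containing $\hat\mu([0,1))$. Time-like curves project and lift, so $\pi_j(\mcp)=\mcp_j$. The pull-backs of $(\rho_j,u_j)$ agree, because they are determined by the metric through \eqref{eq-ein}.

Two points of $\mcp$ with the same image under $\pi_j$ are end points of lifts of two time-like curves with the same end points. Under the additional hypothesis, these curves are homotopic through curves which all lift. By the monodromy theorem, the two points coincide. Thus $\pi_1$ and $\pi_2$ are isometries onto $\mcp_1$ and $\mcp_2$.
\end{proof}

\end{document}
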